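\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\crb}{\mathcal{V}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cinfty}{\mathcal{C}^\infty}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lp}{\preccurlyeq}
\newcommand{\gp}{\succcurlyeq}
\newcommand{\wn}[1]{\lVert #1\rVert_{\Omega}}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{exa}[defn]{Example}
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{thm}[defn]{Theorem}
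\newtheorem{lem}[defn]{Lemma}

\title[Parametrices for involutive structures]{Microlocal regularity and
parametrices\\ for involutive structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every characteristic covector $\sigma$ of a smooth involutive
structure $(M,\crb)$ a number $\tau(\sigma)\in[2,\infty]$, its Lewy type. It
measures how fast the imaginary parts of polynomials in the formal first
integrals can be made to decrease along paths in $M$. We prove that the system
defined by $\crb$, on any $\crb$-bundle, has a pseudodifferential left
parametrix at $\sigma$ if and only if $\tau(\sigma)$ is finite, and that
$1/\tau(\sigma)$ is the critical exponent for the symbol class. This yields a
Hans Lewy theorem for degenerate Levi forms and the critical exponent in the
Cauchy estimates for $\crb$. The corank is arbitrary, and neither local
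integrability nor any symmetry is assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper has two aims. We extend Hans Lewy's theorem on microlocal regularity
to involutive structures whose Levi form degenerates, and we show that the
geometric condition we use is also necessary, once regularity is expressed by
the existence of a pseudodifferential parametrix.

Lewy \cite{Lew} found that a nonzero eigenvalue of the Levi form forces CR
functions to extend holomorphically. Baouendi, Chang and Treves \cite{BCT} gave
a microlocal version for locally integrable structures. Without integrability
one asks for smoothness instead: if the Levi form in a characteristic covector
$\sigma$ has a negative eigenvalue, then $\sigma$ does not belong to the wave
front set of any solution. This was proved for abstract CR manifolds by Berhanu
and Xiao \cite{BX}. Lamel and Braun Rodrigues \cite{LB} proved it for sections
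of $\crb$-bundles over any involutive structure, and applied it to
infinitesimal automorphisms.

The question is then what takes the place of the Levi form when it gives no
information. For a single vector field, subellipticity is characterized by
Egorov's theorem \cite[Chapter 27]{Hor}. For systems, maximal estimates have
been characterized through representations of nilpotent groups, in work of
Helffer and Nourrigat \cite{HN}, Nourrigat \cite{Nou} and Mohsen \cite{Moh}, and
there are bracket conditions which imply subellipticity \cite{AHNP}. A more
geometric approach was started by Treves \cite{Tre} and Maire \cite{Mai} for
tube structures, which have first integrals $x+i\phi(t)$. There one takes the
Fourier transform in $x$ and integrates along paths on which $\xi\cdot\phi$
decreases; see also \cite{DH}, and \cite{BCP} for real-analytic structures of
corank one. Journ\'e and Tr\'epreau \cite{JT} showed that this method covers
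systems which are not subelliptic.

We show that descent along paths is the right criterion for every involutive
structure, provided that the linear functions $\xi\cdot\phi$ are replaced by
polynomials in the first integrals. Let $\crb$ have corank $m$, and fix
coordinates near $p\in M$. A \emph{family of formal first integrals} is a smooth
map $(q,y)\mapsto Z_q(y)\in\C^m$, defined near $(p,p)$, such that the components
of $Z_q$ have $\C$-linearly independent differentials and $LZ_q$ vanishes to
infinite order at $q$ for every section $L$ of $\crb$. Such families always
exist, and we fix one. If $\crb$ is locally integrable, one can take true first
integrals, independent of $q$.

\begin{defn}\label{def:type}
Let $\sigma\ne0$ be a characteristic covector at $p$ and let $k\ge1$. Consider
sequences $q_\nu\to p$ and $r_\nu\to0^+$, and holomorphic polynomials $F_\nu$ on
$\C^m$ which, for some fixed $d$, have degree at most $d$ and coefficients
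bounded by $r_\nu^{-d}$. Assume that $h_\nu=F_\nu\circ Z_{q_\nu}$ vanishes at
$q_\nu$, and let $S_\nu$ be the connected component of $q_\nu$ in
\[
 \{y\in B(q_\nu,r_\nu): \imag h_\nu(y)<r_\nu^k\}.
\]
We call these data a \emph{$k$-trap at $\sigma$} if
\[
 \imag h_\nu>-r_\nu^k\ \text{ on } S_\nu,
 \qquad\text{and}\qquad \sup_{S_\nu}|dh_\nu-\sigma|\longrightarrow0 .
\]
The \emph{Lewy type} $\tau(\sigma)$ is the supremum of all $k$ for which there
is a $k$-trap at $\sigma$.
\end{defn}

In a trap, a path starting at $q_\nu$ cannot lower $\imag h_\nu$ by $r_\nu^k$
unless it first climbs by that amount or leaves the ball. One always has
$\tau(\sigma)\ge2$, with equality if the Levi form in $\sigma$ has a negative
eigenvalue (Proposition~\ref{prop:levi}). Our first result therefore contains
the theorems of \cite{BX,LB} quoted above.

\begin{thm}\label{thm:regularity}
Let $(M,\crb)$ be a $\cinfty$-smooth involutive structure, let $(E,D)$ be a
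$\crb$-bundle, and let $\sigma\in\mathrm T^0_p\setminus\{0\}$ have finite Lewy
type. Then there is a number $\mu$ such that, for all $s\in\R$ and all
distribution sections $u$ near $p$,
\[
 Du\in H^s\text{ at }\sigma\quad\Longrightarrow\quad
 u\in H^{s-\mu}\text{ at }\sigma .
\]
Moreover, $\sigma\notin\WF(Du)$ implies $\sigma\notin\WF(u)$.
\end{thm}

Our main result identifies the analytic meaning of the Lewy type. A left
parametrix of type $(\rho,\delta)$ at $\sigma$ is a microlocal left inverse of
$D$ with symbol in one of H\"ormander's classes $S^\mu_{\rho,\delta}$; see
Definition~\ref{def:parametrix}.

\begin{thm}\label{thm:main}
Let $(M,\crb)$ be a $\cinfty$-smooth involutive structure, let $(E,D)$ be a
$\crb$-bundle, and let $\sigma\in\mathrm T^0_p\setminus\{0\}$.
\begin{enumerate}
\item[(i)] If $0<\rho<1/\tau(\sigma)$, then $D$ has a left parametrix of type
$(\rho,1-\rho)$ at $\sigma$.
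\item[(ii)] If $D$ has a left parametrix of type $(\rho,\delta)$ at $\sigma$,
where $0<\rho\le1$ and $0\le\delta\le1$, then $\rho\le1/\tau(\sigma)$.
\end{enumerate}
In particular, $D$ has a pseudodifferential left parametrix at $\sigma$ if and
only if $\tau(\sigma)<\infty$.
\end{thm}

The same invariant governs the most elementary estimate for solutions. Assume
that $\mathrm T^0_p\neq\{0\}$, and let $\tau(p)$ be the supremum of
$\tau(\sigma)$ over $\mathrm T^0_p\setminus\{0\}$.

\begin{cor}\label{cor:cauchy}
If $k>\tau(p)$, there is an integer $K$ such that the Cauchy estimate
\begin{equation}\label{eq:cauchy}
 |du(q)|\le r^{-k}\sup_{B(q,r)}|u|+\|Du\|_{\mathcal C^K(B(q,r))}
\end{equation}
holds for all $q$ near $p$, all small $r>0$ and all smooth sections $u$ on
$B(q,r)$. If $k<\tau(p)$, there is no such $K$.
\end{cor}

Finite Lewy type is also necessary for subellipticity
(Proposition~\ref{prop:subelliptic}). For an infinitesimal automorphism $X$,
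write $X^\sharp$ as in \cite{LB} for the section $\omega\mapsto\omega(X)$ of
$(\mathrm T')^*$. If $\crb$ is CR, then $X$ is smooth whenever $X^\sharp$ is.

\begin{cor}\label{cor:autos}
Let $X$ be an infinitesimal automorphism of $(M,\crb)$ with distribution
coefficients. Then $X^\sharp$ is smooth near $p$ in each of the following cases:
\begin{enumerate}
\item[(i)] every $\sigma\in\mathrm T^0_p\setminus\{0\}$ has finite Lewy type;
\item[(ii)] $\crb$ is nondegenerate at $p$, and for every
$\sigma\in\mathrm T^0_p\setminus\{0\}$ one of $\pm\sigma$ has finite Lewy type.
\end{enumerate}
\end{cor}

These results have two limits. We obtain no explicit value for the loss $\mu$,
and by Example~\ref{exa:tube} it cannot in general be turned into a gain. Also,
we do not characterize hypoellipticity without bounds: the vector field
$\partial_t+ie^{-1/t^2}\partial_x$ is hypoelliptic and has infinite Lewy type.

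We close with a description of the main difficulty. A trap produces approximate
solutions $e^{i\lambda h}$, and part (ii) of Theorem~\ref{thm:main} follows by
H\"ormander's classical method. For part (i) we must show that there are no
other obstructions. If the estimate we want fails, all we get is an approximate
solution which is defined on a thin set of unknown shape and may oscillate at
many scales. No Fourier transform is available to split it into exponentials.
We use instead that approximate solutions can be multiplied and differentiated.
Among all bounded $m$-tuples of them we choose one with maximal Jacobian. In
these coordinates every bounded approximate solution has bounded derivatives of
all orders, up to factors $\lambda^{o(1)}$, so Taylor's formula produces a
polynomial phase. The argument is modelled on the Cartan--Thullen lemma
\cite{CT} and on the use of maximal determinants by Nagel, Stein and Wainger
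\cite{NSW}. It occupies Section~\ref{sec:wells}. Measuring type by shrinking
families of test objects, as in Definition~\ref{def:type}, follows Catlin
\cite{Cat}.

\section{Involutive structures and their Lewy type}\label{sec:type}

We refer to \cite{BCH} for background. Let $M$ have dimension $N=m+n$, and let
$\crb\subset\C TM$ be a smooth subbundle of rank $n$ which is closed under
brackets. Its annihilator is $\mathrm T'\subset\C T^*M$, and its characteristic
set is $\mathrm T^0=\mathrm T'\cap T^*M$. The Levi form in
$\sigma\in\mathrm T^0_p$ is
\[
 \mathfrak L^\sigma(L)=\frac1{2i}\,\sigma([L,\bar L]).
\]
Following \cite{LB}, a \emph{$\crb$-bundle} is a smooth complex vector bundle
$E$, of positive rank, with a partial connection $D$ along $\crb$ satisfying
$[D_L,D_{L'}]=D_{[L,L']}$. The trivial line bundle with $D_Lu=Lu$ is the basic
example.

We place $p$ at the origin. After permuting the coordinates we can write them as
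$y=(x,t)\in\R^m\times\R^n$, in such a way that $\crb$ has a frame
\[
 L_j=\partial_{t_j}+a_j(y)\cdot\partial_x,\qquad j=1,\dots,n .
\]
These vector fields commute. In a fixed frame of $E$ we have
$D_j:=D_{L_j}=L_j+A_j(y)$ with smooth matrices $A_j$, and the $D_j$ commute as
well. We write $Du=(D_1u,\dots,D_nu)$. We cut off $a_j$ and $A_j$ outside a
neighborhood of $0$, so that the $D_j$ are defined on $\R^N$; commutativity is
only used near $0$. Covectors are split as $\eta=(\eta',\eta'')\in\R^m\times\R^n$.

\begin{defn}\label{def:parametrix}
A \emph{left parametrix of type $(\rho,\delta)$ at $\sigma$} consists of matrix
symbols $p_1,\dots,p_n$ which satisfy, for some $\mu$,
\[
 |\partial_y^\beta\partial_\eta^\alpha p_j(y,\eta)|
 \le C_{\alpha\beta}(1+|\eta|)^{\mu-\rho|\alpha|+\delta|\beta|},
\]
and for which $\sum_j\Op(p_j)D_j-\Op(a)$ has a smooth kernel. Here
$a\in S^0_{1,0}$ is some symbol which equals the identity, for large $|\eta|$,
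in a conic neighborhood of $(p,\sigma)$.
\end{defn}

We shall use approximate first integrals and approximately parallel frames,
much as in \cite{BX,LB}.

\begin{lem}\label{lem:formal}
There are smooth maps $\cZ(s;y)\in\C^m$ and $H(s;y)$, the latter matrix-valued,
defined near the origin in $\R^n\times\R^N$, such that on $\{t=s\}$ we have
$\cZ=x$ and $H=\mathrm{Id}$, and $L_j\cZ$ and $D_jH$ vanish to infinite order.
\end{lem}

\begin{proof}
Since the $D_j$ commute and $L_jt_l=\delta_{jl}$, the formal series
$\sum_\alpha(s-t)^\alpha D^\alpha u_0/\alpha!$ is annihilated by every $D_j$.
Apply Borel's lemma to this series with $u_0=\mathrm{Id}$, and to the
corresponding series for the $L_j$ with $u_0=x$.
\end{proof}

In particular, writing $q=(x_q,t_q)$, the maps $\cZ(t_q;\cdot)$ form a family of
formal first integrals.

\begin{rmk}\label{rmk:type}
Suppose that the conditions of Definition~\ref{def:type} hold with a number
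$0<\eps_\nu\le r_\nu^k$ in both places where $r_\nu^k$ occurs. Then we get a
$k$-trap by shrinking $r_\nu$ to $\eps_\nu^{1/k}$. It follows that $k$-traps
exist for all $1\le k<\tau(\sigma)$, and that $\tau(\sigma)$ is unchanged by
changes of coordinates and by positive rescaling of $\sigma$. We normalize
$|\sigma|=1$. Theorem~\ref{thm:main}, which we prove for every choice of the
family $Z_q$, shows that $\tau(\sigma)$ does not depend on that choice either.
Finally, there is an affine function $h$ of $Z_p$ with $h(p)=0$ and
$dh(p)=\sigma$. It satisfies $\imag h=O(|y|^2)$, and so $\tau(\sigma)\ge2$.
\end{rmk}

We usually drop the index $\nu$. Given a $k$-trap, we put
\begin{equation}\label{eq:g}
 \eps=r^k,\qquad g=\frac{\imag h}{\eps}+\frac{2|y-q|^2}{r^2}.
\end{equation}
Then $g(q)=0$, and $g\ge1$ on $\partial S$. On $B(q,r)$, each derivative of $h$
is $O(r^{-d})$ and each derivative of $L_jh$ is $O(r^\infty)$.

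\subsection{The Lewy type and the Levi form}

\begin{prop}\label{prop:levi}
\leavevmode
\begin{enumerate}
\item[(i)] If $\mathfrak L^\sigma$ has a negative eigenvalue, then
$\tau(\sigma)=2$.
\item[(ii)] Let $\crb$ be CR, and let $M_0\ni p$ be a submanifold with
$\crb_p\cap\C T_pM_0=\{0\}$. Assume that there are $k>2$ and $c>0$ such that,
for all $\theta\in\mathrm T^0_y$ near $\sigma$, the form $\mathfrak L^\theta$
has an eigenvalue at most $-c\dist(y,M_0)^{k-2}$. Then $\tau(\sigma)\le k$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider a $k_1$-trap, with $\eps=r^{k_1}$, and let $L=\sum c_jL_j$ with a
constant unit vector $(c_j)$. We have
$L\bar L\imag h=dh([L,\bar L])/2i+O(r^\infty)$, and $[L,\bar L]/2i$ is real.
Hence, at a local minimum of $\imag h+\eps w$,
\begin{equation}\label{eq:min}
 \frac1{2i}(d\real h)([L,\bar L])+\eps\real L\bar Lw\ge-O(r^\infty).
\end{equation}

For (i), take $w=2|y-q|^2/r^2$. By \eqref{eq:g} there is a minimum in $S$. If
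$k_1>2$, then \eqref{eq:min} gives $\mathfrak L^\sigma(L)\ge0$ in the limit, for
every $L$. This is a contradiction.

For (ii), suppose $k_1>k$. Put $s=B\eps^{1/k}=o(r)$ with a large constant $B$.
Choose a smooth function $0\le\chi\le1/2$ on $[0,\infty)$, with compact support
and $\chi(v)=1/2-v/4$ on $[0,1]$, and take
\[
 w=2|y-q|^2/r^2+\chi\bigl(\dist(y,M_0)^2/s^2\bigr).
\]
Again there is a minimum point $y\in S$, and there $d\imag h=O(\eps/s)$. In the
CR case $\mathrm T^0$ is the kernel of the map $T^*M\to\crb^*$, which has
constant rank. Thus $d\real h(y)$ is within $O(\eps/s)$ of some
$\theta\in\mathrm T^0_y$, and
\[
 \mathfrak L^\theta(L)+\eps\real L\bar Lw\ge-o(\eps/s^2).
\]
Choose $L$ as in the hypothesis. If $\dist(y,M_0)\ge s$, the left side is at
most $(C-cB^k)\eps/s^2$, with $C$ independent of $B$. If $\dist(y,M_0)<s$, it is
at most $-c'\eps/s^2$ with $c'>0$, because $\real L\bar L\dist(\cdot,M_0)^2$ is
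bounded below near $p$ by a positive constant. For large $B$ both cases are
impossible.
\end{proof}

\subsection{Two examples}

\begin{exa}\label{exa:tube}
Let $m=1$ and $Z=x+i\phi(t)$, where $\phi$ is real-analytic, vanishes to second
order at $0$, and has no local minimum near $0$. Let $\theta<1$ be an exponent
for the {\L}ojasiewicz inequality $|\nabla\phi|\ge c|\phi|^\theta$. Following
$-\nabla\phi$ with $x$ fixed, we lower $\phi$ by $3\eps$ along a path of length
$O(\eps^{1-\theta})$. A critical point can only be met at level zero, and we
leave it along an arbitrarily short segment. In a trap at $dx$ we have
$F'=1+o(1)$, so the path lowers $\imag h$ by more than $\eps$ without climbing
by $\eps$. Hence $\tau(dx)\le1/(1-\theta)$, and
Theorem~\ref{thm:regularity} recovers Maire's theorem \cite{Mai}. By \cite{JT},
some of these structures satisfy no subelliptic estimate.
\end{exa}

\begin{exa}
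Let $M\subset\C^3$ be given by $\imag w=x_1^3-x_1^4|z_2|^2$, where
$x_1=\real z_1$, and let $\sigma=d\real w$ at the origin. The Levi form has a
negative eigenvalue wherever $x_1\ne0$, yet $\tau(\sigma)=\infty$. Indeed, for
$\delta\to0^+$ take $q=(\delta,0,i\delta^3)$, $r^k=\delta^3$ and
$h=w-3i\delta^2z_1+2i\delta^3$. Then
\[
 \imag h=(x_1-\delta)^2(x_1+2\delta)-x_1^4|z_2|^2 .
\]
So $S\subset\{0<x_1<2\delta\}$, and there $\imag h\ge-16\delta^4$. This is a
$k$-trap for every $k$. Note that $\imag h<-r^k$ at $x_1=-3\delta$, so the
passage to a connected component in Definition~\ref{def:type} matters.
\end{exa}

\section{From approximate solutions to polynomial phases}\label{sec:wells}

This section is independent of the involutive structure. All objects depend on a
parameter $\lambda$ which tends to infinity along a sequence, and we pass to
subsequences freely. A quantity is \emph{moderate} if it is $O(\lambda^C)$ for
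some $C$, and \emph{negligible} if it is $O(\lambda^{-C})$ for every $C$. We
write $A\lp B$ if $A\le\lambda^{o(1)}B$, and $A\approx B$ if $A\lp B\lp A$. Bounds
for functions are uniform on the set in question.

We are given numbers $1\le\Lambda\le\lambda$, open sets
$\Omega\subset\R^N_y\times\C^m_z$ lying in a fixed ball, and smooth functions
$\Phi\colon\Omega\to\R$ with
\begin{equation}\label{eq:Phi}
 |\partial_z\Phi|\lp\Lambda,\qquad|\partial_y\Phi|\lp\lambda .
\end{equation}

\begin{defn}\label{def:well}
An \emph{approximate solution} on $S\subset\Omega$ is a function $g$, smooth on
an open set containing $S$ and holomorphic in $z$, such that $g$ is moderate and
$\partial_yg$ is negligible on $S$.

A \emph{well} is a nonempty open set $S\Subset\Omega$ together with a real
function $\varphi$, smooth near $\bar S$ and pluriharmonic in $z$, such that:
\begin{enumerate}
\item[(a)] $|\partial_z\varphi|\lp\Lambda$ on $S$, and $\partial_y\varphi$ is
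negligible on $S$;
\item[(b)] $f=\varphi-\Phi$ is positive in $S$ and vanishes on $\partial S$;
\item[(c)] the \emph{depth} $d=\max_Sf$ satisfies $d\approx1$.
\end{enumerate}
\end{defn}

The result of this section says that, at the price of an arbitrarily small power
of $\lambda$ in the depth, $\varphi$ can be taken to be the real part of a
polynomial of bounded degree.

\begin{thm}\label{thm:wells}
Assume that a well exists, and let $0<\kappa<1/2$. Then, along a subsequence,
there are points $P_0\in\Omega$ and polynomials $F(z)$ of bounded degree with
moderate coefficients such that $\real F(P_0)=\Phi(P_0)$ and the following
holds. The connected component $\mathcal K$ of $P_0$ in
$\{\real F-\Phi>-\lambda^{-2\kappa}\}$ is relatively compact in $\Omega$, and
\[
 \real F-\Phi\le\lambda^{-1},\qquad|\partial_zF|\lp\Lambda
 \qquad\text{on }\mathcal K .
\]
\end{thm}

\subsection{Constructions with wells}

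For a well $S$ we put
\[
 S_\theta=\{f>(1-\theta)d\}\cap S,\qquad S^*=S_{1/\log\lambda}.
\]
Both $S_{1/2}$ and $S^*$ are wells, once a constant is subtracted from
$\varphi$. Since $|\partial_zf|\lp\Lambda$, every point of $S_{1/2}$ is the
center of a $z$-ball of radius $\gp1/\Lambda$ which lies in $S$. By Cauchy's
estimates, if $g$ is an approximate solution on $S$, then the
$\partial g/\partial z_j$ are approximate solutions on $S_{1/2}$, and there
\begin{equation}\label{eq:cauchyz}
 |\partial_zg|\lp\Lambda\sup_S|g| .
\end{equation}
In the same way the $\partial\varphi/\partial z_j$ are approximate solutions on
$S_{1/2}$.

\begin{lem}\label{lem:large}
Let $S$ be a well and let $g$ be an approximate solution on $S_{1/2}$. Assume
that $b=\sup_{S^*}|g|$ has a moderate inverse. Then there is a well
$S'\subset S_{1/2}$ on which $|g|\gp b$.
\end{lem}

\begin{proof}
Choose $C\ge1$ with $|g|\le\lambda^C$ and $b\ge\lambda^{-C}$. On $S_{1/2}$ put
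\[
 c=\frac d{16C\log\lambda},\qquad f'=f+c\log\frac{|g|}b,\qquad
 S'=\{f'>\sup f'-c\}.
\]
We have $f'\le f+d/8$ and $\sup f'\ge d-d/\log\lambda$. Hence
$S'\subset S_{1/4}\Subset S_{1/2}$ for large $\lambda$. So the supremum is
attained, and $f'=\sup f'-c$ on $\partial S'$. Since $f\le d$, on $S'$ we also
have $c\log(|g|/b)\ge-d/\log\lambda-c$, that is, $|g|\ge e^{-16C-1}b$.

In particular $\partial_y\log|g|$ is negligible on $S'$. Let $P\in S'$. There is
a $z$-ball about $P$, of radius $\gp1/\Lambda$ and contained in $S_{1/2}$, on
which $|f-f(P)|\le c$. Since $f'\le f'(P)+c$, we get $|g|\le e^2|g(P)|$ on this
ball. Cauchy's estimate gives $|\partial_z\log|g||\lp\Lambda$ at $P$. Therefore
$S'$ is a well of depth $c$ for the function $\varphi+c\log|g|+\mathrm{const}$.
\end{proof}

We shall twice use a diagonal argument. Suppose that for each $j$ we have a well,
defined along a subsequence which depends on $j$, possibly with approximate
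solutions bounded by $1$ on it. From the $j$th sequence we pick one term, so far
out that every factor $\lambda^{o(1)}$ involved is at most $\lambda^{1/j}$ and
every negligible quantity involved is at most $\lambda^{-j}$. These terms again
form a well with approximate solutions. Lower bounds $\gp\lambda^{a_j}$ with
$a_j\to a$ become a lower bound $\gp\lambda^a$.

\begin{lem}\label{lem:freeze}
Let $g$ be an approximate solution on a well $S$. Along a subsequence, there is
a well contained in $S$ on which either $g$ is negligible, or
$|g|\approx\lambda^a$ for some $a\in\R$.
\end{lem}

\begin{proof}
Consider the numbers $a'$ such that, along some subsequence, $|g|\gp\lambda^{a'}$
on some well contained in $S$. If there are none, then $g$ is negligible on
$S^*$ by Lemma~\ref{lem:large}. Otherwise their supremum $a$ is finite, and by
the diagonal argument it is attained on a well $S'$. By
Lemma~\ref{lem:large} and the definition of $a$, we have $|g|\lp\lambda^a$ on
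$(S')^*$.
\end{proof}

\subsection{Coordinates with maximal Jacobian}

Let $J$ be the supremum of the numbers $a$ for which there exist, along some
subsequence, a well $S$ and approximate solutions $Y=(Y_1,\dots,Y_m)$ on $S$ with
\begin{equation}\label{eq:J}
 |Y|\le1,\qquad|\det\partial Y/\partial z|\gp\lambda^a\qquad\text{on }S .
\end{equation}
Taking for $Y$ a constant multiple of $z$ shows that $J\ge0$, and
\eqref{eq:cauchyz} shows that $J\le m$. By the diagonal argument the supremum is
attained. We fix $S$ and $Y$ satisfying \eqref{eq:J} with $a=J$. After replacing
$S$ by $S_{1/2}$, we have $|\partial_zY|\lp\Lambda$, and the entries of
$\partial Y/\partial z$ and of its inverse are approximate solutions on $S$. For
fixed $y$ the $Y_i$ are local holomorphic coordinates, and we write
$\partial_i=\partial/\partial Y_i$. We do not claim that $Y$ is injective in $z$.

\begin{lem}\label{lem:CT}
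Let $S'\subset S$ be a well, and let $g$ be an approximate solution on $S'$ with
$|g|\lp\lambda^a$. Then $\partial_ig$ is an approximate solution on $(S')^*$, and
$|\partial_ig|\lp\lambda^a$ there.
\end{lem}

\begin{proof}
Only the bound needs proof. If it fails, then
$\sup_{(S')^*}|\partial_ig|\ge\lambda^{a+2\gamma}$ along a subsequence, for some
$\gamma>0$. Replace $Y_i$ by $\lambda^{-a-\gamma}g$ and divide the resulting
tuple by $2$. This gives a tuple $\tilde Y$ with $|\tilde Y|\le1$ on $S'$ and
\[
 \det\frac{\partial\tilde Y}{\partial z}
 =2^{-m}\lambda^{-a-\gamma}\,\partial_ig\,\det\frac{\partial Y}{\partial z}.
\]
This determinant is an approximate solution on $S'_{1/2}$, and the supremum of
its modulus over $(S')^*$ is $\gp\lambda^{J+\gamma}$. By Lemma~\ref{lem:large},
its modulus is $\gp\lambda^{J+\gamma}$ throughout some well. This contradicts the
definition of $J$.
\end{proof}

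\subsection{Proof of Theorem~\ref{thm:wells}}

We shrink the well several times, and keep the notation $S,\varphi,f,d$ for the
current one.

\emph{Step 1: pivots.} By Lemma~\ref{lem:CT} we may assume that the entries
$\partial_iz_j$ of the matrix $\partial z/\partial Y$ are $\lp1$. By
Lemma~\ref{lem:freeze} we may assume that each of its minors is either
negligible or of modulus $\approx\lambda^a$ for some $a$. Put $\Delta_0=1$ and
\[
 \Delta_{l,i}=\det\frac{\partial(z_1,\dots,z_l)}{\partial(Y_1,\dots,Y_{l-1},Y_i)}
 \quad(i\ge l),\qquad\Delta_l=\Delta_{l,l}.
\]
Suppose that $\Delta_{l-1}$ is not negligible. If all the $\Delta_{l,i}$ were
negligible, then subtracting a moderate combination of the first $l-1$ rows from
the $l$th row would make that row negligible. This is impossible, since
$|\det\partial z/\partial Y|\gp\lambda^{-m}$. We renumber $Y_l,\dots,Y_m$ so that
$\Delta_l$ has the largest exponent among the $\Delta_{l,i}$. Doing this for
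$l=1,\dots,m$, we obtain approximate solutions $g_{l,i}=\Delta_{l,i}/\Delta_{l-1}$
and fixed real powers $s_l$ of $\lambda$ such that
\[
 |g_{l,i}|\lp s_l,\qquad|g_{l,l}|\approx s_l .
\]
Let $C_0=2(N+2m)$, and fix an integer $K_*$ so large that
\begin{equation}\label{eq:delta}
 \delta:=\lambda^{C_0+1-\kappa(K_*-1)}\le\min(s_1,\dots,s_m,\lambda^{-C_0-4}).
\end{equation}
Put $K_l=(m-l+1)K_*+1$. After applying Lemma~\ref{lem:CT} finitely many times, we
have on $S$, for $|\alpha|\le K_0$,
\begin{equation}\label{eq:derivs}
 |\partial^\alpha z|\lp1,\qquad|\partial^\alpha g_{l,i}|\lp s_l,\qquad
 |\partial^\alpha\partial_i\varphi|\lp\lambda,
\end{equation}
and all these functions are approximate solutions.

\emph{Step 2: a set on which $Y$ is almost constant.} Let $P_0\in\bar S$ be a
maximum point of $f+\frac d8|Y|^2$, and let $Y^0=Y(P_0)$. Put
\[
 \varphi_1=\varphi+\tfrac d4\real\bigl(Y\cdot\overline{Y^0}\bigr)-c_1,
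 \qquad f_1=\varphi_1-\Phi,
\]
where $c_1$ is chosen so that $f_1(P_0)=0$. Then
$c_1=\max(f+\frac d8|Y|^2)+\frac d8|Y^0|^2\ge d$, and
\[
 f_1\le-\tfrac d8|Y-Y^0|^2,\qquad f_1\le f-\tfrac34d .
\]
Let $\Sigma_0$ be the connected component of $P_0$ in
$\{f_1\ge-2\lambda^{-2\kappa}\}\cap\bar S$. It is a compact subset of $S_{1/2}$.
Let $\Sigma$ be the union of those closed cubes of a grid of mesh $\lambda^{-2}$
which meet $\Sigma_0$. Since the gradients of $f$ and $Y$ are $\lp\lambda$, we
have $\Sigma\subset S$ and
\[
 |Y-Y^0|\lp\lambda^{-\kappa}\quad\text{on }\Sigma .
\]
The set $\Sigma$ is a connected union of $O(\lambda^{C_0})$ cubes. So any of its
points is joined to $P_0$ by a path in $\Sigma$ of length at most
$\lambda^{C_0}$.

\emph{Step 3: Taylor's formula.} Let $T$ be an $m$-tuple of approximate solutions
on $\Sigma$ such that
\begin{equation}\label{eq:coords}
 T(P_0)=0,\qquad|T|\lp\lambda^{-\kappa},\qquad|\partial_zT|\lp\lambda,\qquad
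 (\partial T/\partial z)^{-1}\text{ is moderate}.
\end{equation}
Let $K\ge K_*$ and $B\ge1$. Assume that the $\partial_T^\alpha g$ are approximate
solutions on $\Sigma$ for $|\alpha|\le K$, and that they are $\lp B$ for
$|\alpha|=K$. We claim that
\begin{equation}\label{eq:taylor}
 \Bigl|g-\sum_{|\alpha|<K}\partial_T^\alpha g(P_0)\frac{T^\alpha}{\alpha!}\Bigr|
 \lp B\delta\quad\text{on }\Sigma .
\end{equation}
Indeed, fix $P\in\Sigma$ and consider the function
\[
 P'\longmapsto\sum_{|\alpha|<K}\partial_T^\alpha g(P')\,
 \frac{(T(P)-T(P'))^\alpha}{\alpha!}.
\]
Its $y$-derivatives are negligible. In its $z$-derivatives all terms cancel
except those containing derivatives of $g$ of order $K$. Hence its gradient is
$\lp B\lambda^{1-\kappa(K-1)}$. Integrating from $P_0$ to $P$ gives
\eqref{eq:taylor}.

For $K\ge K_*$, call a tuple $T$ with $T(P_0)=0$ \emph{$K$-admissible} if its
$Y$-derivatives of order at most $K$ are approximate solutions on $\Sigma$ and
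are $\lp1$, and if $|\det\partial T/\partial Y|\gp1$ on $\Sigma$. The tuple
$Y-Y^0$ satisfies \eqref{eq:coords}. Applying \eqref{eq:taylor} in these
coordinates shows that every admissible tuple satisfies \eqref{eq:coords} too.
By the chain rule, bounds for all derivatives up to order $K$ pass back and forth
between $Y$ and a $K$-admissible tuple.

\emph{Step 4: polynomial coordinates.} We construct functions
\begin{equation}\label{eq:T}
 T_l=\frac{z_l-p_l(T_1,\dots,T_{l-1})}{s_l},\qquad l=1,\dots,m,
\end{equation}
where $p_l$ is a polynomial of bounded degree with coefficients $\lp1$, such that
\[
 T^{(l)}=(T_1,\dots,T_l,\,Y_{l+1}-Y^0_{l+1},\dots,Y_m-Y^0_m)
\]
is $K_l$-admissible. For $l=0$ there is nothing to do. Suppose that $T^{(l-1)}$
has been constructed. Write $K=K_{l-1}$, and write $\partial'$ for derivatives in
the coordinates $T^{(l-1)}$.

For $i\ge l$, the vector field $\partial'_i$ annihilates $z_1,\dots,z_{l-1}$,
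because these are polynomials in $T_1,\dots,T_{l-1}$. Also
$\partial'_iY_j=\delta_{ij}$ for $j\ge l$. Cramer's rule therefore gives
\begin{equation}\label{eq:cramer}
 \partial'_iz_l=g_{l,i},\qquad i\ge l .
\end{equation}
Take the Taylor polynomial of $z_l$ at $P_0$, of degree $K-1$, in the coordinates
$T^{(l-1)}$. Let $p_l$ be the sum of those terms which involve only
$T_1,\dots,T_{l-1}$, and put $e=z_l-p_l$. A derivative of $e$ of order less than
$K$ vanishes at $P_0$ if it involves only the first $l-1$ coordinates. Otherwise
it is $\lp s_l$, by \eqref{eq:cramer} and \eqref{eq:derivs}. The derivatives of
$e$ of order $K$ are those of $z_l$, so they are $\lp1$ on $\Sigma$.

For $|\beta|\le K-K_*=K_l$ we apply \eqref{eq:taylor} to $(\partial')^\beta e$,
with order $K-|\beta|$, and get
\[
 |(\partial')^\beta e|\lp s_l+\delta\lp s_l\quad\text{on }\Sigma .
\]
So the derivatives of $T_l=e/s_l$ up to order $K_l$ are $\lp1$. The Jacobian of
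$T^{(l)}$ with respect to $T^{(l-1)}$ is $g_{l,l}/s_l$, which has modulus
$\approx1$. This completes the induction.

\emph{Step 5: the phase.} By \eqref{eq:T}, the components of $T=T^{(m)}$ are
polynomials in $z$ of bounded degree with moderate coefficients. The tuple $T$ is
$(K_*+1)$-admissible. By \eqref{eq:derivs}, the $T$-derivatives of $\varphi_1$ of
orders $1,\dots,K_*+1$ are approximate solutions on $\Sigma$ and are
$\lp\lambda$. Define
\[
 F=\varphi_1(P_0)+2\sum_{1\le|\alpha|\le K_*}
 \partial_T^\alpha\varphi_1(P_0)\frac{T^\alpha}{\alpha!}.
\]
This is a polynomial in $z$ of bounded degree with moderate coefficients. Applying
\eqref{eq:taylor} to $2\partial\varphi_1/\partial T_i$ and using
\eqref{eq:delta}, we find
\[
 |2\partial_z\varphi_1-\partial_zF|\lp\lambda^2\delta\le\lambda^{-C_0-2}
 \quad\text{on }\Sigma .
\]
Thus $|\partial_zF|\lp\Lambda$ on $\Sigma$. Since $\partial_y\varphi_1$ is
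negligible, integration along paths gives $|\varphi_1-\real F|\le\lambda^{-1}$ on
$\Sigma$. In particular $\real F-\Phi\le f_1+\lambda^{-1}\le\lambda^{-1}$ there.

It remains to show that $\mathcal K\subset\Sigma_0$. The set
$\mathcal K\cap\Sigma_0$ contains $P_0$ and is closed in $\mathcal K$. At each of
its points $f_1>-\lambda^{-2\kappa}-\lambda^{-1}>-2\lambda^{-2\kappa}$, so it is
also open. Hence it equals $\mathcal K$. \qed

\section{Microlocal estimates at covectors of finite Lewy type}\label{sec:estimates}

We return to the setting of Section~\ref{sec:type}. The estimate we are after
loses derivatives, so commutators with frequency cutoffs cannot be absorbed. We
therefore localize with a Gaussian transform of the kind introduced in
\cite{BT,BCT}, which commutes with $D$ up to errors $O(\lambda^{-\infty})$.

\subsection{A Gaussian transform}

Fix $0<\rho_1<1/2$. For large $\lambda$ put
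\[
 r=\lambda^{-\rho_1},\qquad\Lambda=\lambda r,\qquad\text{so that}\quad
 \Lambda r=\lambda^{1-2\rho_1}.
\]
Let $q=(x_q,t_q)$ be close to $p$ and let $\zeta\in\R^m$ with $|\zeta|\le2\lambda$.
We abbreviate $\cZ=\cZ(t_q;\cdot)$ and $H=H(t_q;\cdot)$. Fix
$\chi\in\cinfty_c(\{|x|<3\})$ with $\chi=1$ for $|x|\le2$, and write
$\langle z\rangle^2=\sum z_j^2$. We define
\[
 Gu(t,z)=\Lambda^m\int\chi\Bigl(\frac{\tilde x-x_q}r\Bigr)\,
 e^{-i\zeta\cdot\cZ-\Lambda^2\langle z-\cZ\rangle^2}\,H^{-1}u\,\det\cZ_x\,d\tilde x,
\]
where $\cZ$, $H$ and $u$ are evaluated at $(\tilde x,t)$. This is an entire
function of $z$. With $y=(x,t)$ we set
\[
 \Omega=\{(y,z):|y-q|<r,\ |z-\cZ(y)|<1/\Lambda\},\qquad
 \wn w=\sup_\Omega|w(t,z)|\,e^{-\imag\zeta\cdot\cZ(y)} .
\]

\begin{lem}\label{lem:G}
The following hold for bounded smooth $u$, uniformly in $q$ and $\zeta$.
\begin{enumerate}
\item[(a)] $\wn{Gu}\le C\sup_{B(q,4r)}|u|$.
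\item[(b)] $\wn{\partial_{t_j}Gu-GD_ju}=O(\lambda^{-\infty})\sup|u|$.
\item[(c)] If $\gamma>0$ and $\hat u$ is supported in
$\{\xi:|\xi'-\zeta|\ge\lambda^\gamma\Lambda\}$, then
$\wn{Gu}=O(\lambda^{-\infty})\sup|u|$.
\item[(d)] With $g_\zeta(\xi)=\exp(-|\xi'-\zeta|^2/4\Lambda^2)$, we have
\[
 Gu(t_q,x_q)=\pi^{m/2}e^{-i\zeta\cdot x_q}\Op(g_\zeta)u(q)
 +O(\lambda^{-\infty})\sup|u| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $|t-t_q|<r$, all $x$-derivatives of $\cZ-x$ are $O(r)$. Hence those of
$\zeta\cdot(\cZ-x)$ are $O(\Lambda)$, and
$\cZ(\tilde x,t)-\cZ(x,t)=\tilde x-x+O(r|\tilde x-x|)$. It follows that on $\Omega$
\[
 e^{-\imag\zeta\cdot\cZ(y)}Gu(t,z)
 =\int e^{-i\zeta\cdot\tilde x}k(\tilde x)u(\tilde x,t)\,d\tilde x,\qquad
 |\partial^\alpha k|\le C_\alpha\Lambda^{m+|\alpha|}e^{-\Lambda^2|\tilde x-x|^2/2}.
\]
This proves (a). Under the assumption of (c), for each $K$ we can write
$e^{-i\zeta\cdot x}u=\Delta_x^Kv$ with
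$|v|\le C_K(\lambda^\gamma\Lambda)^{-2K}\sup|u|$, and we integrate by parts. For
(d), note that $\cZ=x$ and $H=\mathrm{Id}$ when $t=t_q$, and that dropping $\chi$
causes an error $O(e^{-\Lambda^2r^2})\sup|u|$.

For (b), let $L_j^\sharp=\partial_{t_j}-(\cZ_x^{-1}\cZ_{t_j})\cdot\partial_x$. Then
$L_j^\sharp\cZ=0$, and
$L_j-L_j^\sharp=(\cZ_x^{-1}L_j\cZ)\cdot\partial_x$. The identity
$\partial_{t_j}\det\cZ_x=\operatorname{div}_x(\det\cZ_x\;\cZ_x^{-1}\cZ_{t_j})$
shows that
\[
 \partial_{t_j}\int v\det\cZ_x\,d\tilde x=\int(L_j^\sharp v)\det\cZ_x\,d\tilde x
\]
whenever $v$ has compact support in $\tilde x$. We apply this to the integral
defining $Gu$. The exponential is annihilated by $L_j^\sharp$. The derivative of
the cutoff is supported in $|\tilde x-x|\ge r$, where the Gaussian is
$O(\lambda^{-\infty})$. Finally,
\[
 L_j^\sharp(H^{-1}u)=H^{-1}D_ju-H^{-1}(D_jH)H^{-1}u
 -(\cZ_x^{-1}L_j\cZ)\cdot\partial_x(H^{-1}u).
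\]
The first term gives $GD_ju$. In the other two, the coefficients and their
derivatives are $O(r^\infty)$. After an integration by parts in the last term,
both contribute $O(\lambda^{-\infty})\sup|u|$.
\end{proof}

\begin{prop}\label{prop:core}
Assume that $\rho_1<1/\tau(\sigma)$. There are $\mu$ and $c>0$ with the following
property. For every $K$ and all $\lambda\ge\lambda_K$, the estimate
\begin{equation}\label{eq:core}
 |Gu(t_q,x_q)|\le\lambda^\mu\sum_j\wn{GD_ju}+\lambda^{-K}\sup|u|
\end{equation}
holds whenever $|q|<c$, $|\zeta-\lambda\sigma'|<c\lambda$, and $u$ is bounded and
smooth.
\end{prop}

\begin{proof}
We use the maximum norm on the fibers of $E$. Suppose that the statement is false.
Then for each $\nu$, with $\mu=\nu$ and $c=1/\nu$, there is a $K_\nu$ for which
\eqref{eq:core} fails for arbitrarily large $\lambda$. We choose a counterexample
$(\lambda,q,\zeta,u)$ with $\sup|u|=1$. We take $\lambda=\lambda_\nu\ge\nu$ so
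large that $\log\lambda\ge4K_\nu$ and that the error in Lemma~\ref{lem:G}(b) is at
most $\lambda^{-K_\nu-\nu}$. Let $w$ be a component of $Gu$ for which
$b=|w(t_q,x_q)|$ is largest. Then
\begin{equation}\label{eq:w}
 b\ge\lambda^{-K_\nu},\qquad\wn w\le C,\qquad
 \wn{\partial_{t_j}w}\le2\lambda^{-\nu}b .
\end{equation}

\emph{Construction of a well.} On $\Omega$ put
\[
 Q=\frac{|y-q|^2}{r^2}+\Lambda^2|z-\cZ(y)|^2,\qquad
 \Phi=\imag\zeta\cdot\cZ(y)+(\log\lambda)^2Q .
\]
Then \eqref{eq:Phi} holds. The function $f=\log|w|-\Phi$ equals
$\log b\ge-(\log\lambda)^2/4$ at the point $(q,x_q)$, and it is at most
$C-(\log\lambda)^2/2$ where $Q\ge1/2$. Hence $f$ attains its maximum, and
$S=\{f>\max f-1\}$ lies in $\{Q<1/2\}\Subset\Omega$.

On $S$ we have $|w|e^{-\imag\zeta\cdot\cZ(y)}\ge b/e$. Since $w$ does not depend
on $x$, \eqref{eq:w} shows that $\partial_y\log|w|$ is negligible on $S$. For
$P\in S$, the $z$-ball of radius $\Lambda^{-1}(\log\lambda)^{-2}$ about $P$ lies
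in $\Omega$, and $\Phi$ varies on it by $O(1)$. So $|w|\le C|w(P)|$ on this ball,
and $|\partial_z\log|w||\lp\Lambda$ at $P$. Thus $S$ is a well of depth $1$ for
$\varphi=\log|w|+\mathrm{const}$.

\emph{Construction of a trap.} Choose $\kappa>0$ so small that
\[
 k:=\frac{1+2\kappa}{\rho_1+3\kappa}>\tau(\sigma).
\]
Let $P_0=(y_0,z_0)$, $F$ and $\mathcal K$ be given by Theorem~\ref{thm:wells}, and
let $v=z_0-\cZ(y_0)$. Define
\begin{equation}\label{eq:h0}
 h^0=\lambda^{-1}\bigl(\zeta\cdot\cZ-iF(\cZ+v)\bigr)+\mathrm{const},
 \qquad h^0(y_0)=0 .
\end{equation}

We first rewrite $h^0$ in terms of the given formal first integrals $Z_{y_0}$.
Every formal power series at $y_0$ is a series in $Z_{y_0}-Z_{y_0}(y_0)$ and
$t-t_{y_0}$, and in these variables $L_j$ acts as $\partial/\partial t_j$. All
derivatives of $L_j\cZ$ at $y_0$ are negligible. Hence, in the series of $\cZ$,
the coefficients of all monomials containing $t-t_{y_0}$ are negligible. So for
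every $K$ there are polynomial maps $\Pi$, of degree at most $K$ and with bounded
coefficients, such that $\cZ-\Pi\circ Z_{y_0}$ vanishes at $y_0$ and is $O(r^K)$ in
$\mathcal C^1(B(y_0,r))$. Let $h$ be obtained from \eqref{eq:h0} by substituting
$\Pi\circ Z_{y_0}$ for $\cZ$. It is a polynomial in $Z_{y_0}$ of bounded degree
with moderate coefficients, and $h(y_0)=0$. Since $F$ is already fixed, we can
choose $K$ so that $h-h^0=O(\lambda^{-3})$ in $\mathcal C^1(B(y_0,r))$.

Let $r'=r\lambda^{-3\kappa}$ and $\eps=\frac12\lambda^{-1-2\kappa}=\frac12(r')^k$.
For $y\in B(y_0,r')\cap B(q,r)$, the point $\hat y=(y,\cZ(y)+v)$ lies in $\Omega$,
and $Q(\hat y)-Q(P_0)=O(\lambda^{-3\kappa})$. Therefore
\begin{equation}\label{eq:slice}
 (\real F-\Phi)(\hat y)=-\lambda\imag h(y)+o(\lambda^{-2\kappa}).
\end{equation}
Consider a path in $B(y_0,r')$ which starts at $y_0$ and along which
$\imag h<\eps$. As long as it stays in $B(q,r)$, its lift $\hat y$ stays in
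$\mathcal K$, by \eqref{eq:slice}. Since $\mathcal K\Subset\Omega$, the path never
leaves $B(q,r)$. Along the path, Theorem~\ref{thm:wells} and \eqref{eq:slice} now
give $\imag h>-\eps$, and
\[
 dh=\lambda^{-1}(\zeta-i\partial_zF)\cdot d\cZ+o(1)=\sigma'\cdot d\cZ+o(1).
\]
As $\nu\to\infty$, the right side tends to the element of $\mathrm T'_p$ whose
$dx$-component is $\sigma'$, and this element is $\sigma$. By
Remark~\ref{rmk:type} we have found a $k$-trap at $\sigma$. This contradicts
$k>\tau(\sigma)$.
\end{proof}

\subsection{Estimates in frequency windows}

Fix $0<\rho<1/2$. For $\eta\in\R^N$ write $\lambda=|\eta|$ and
$W=\lambda^{1-\rho}$. For a function $\psi$ on $\R^N$, let $\psi_\eta$ be the
Fourier multiplier with symbol $\xi\mapsto\psi((\xi-\eta)/W)$. If
$\psi\in\cinfty_c$, the kernel of $\psi_\eta$ has bounded $L^1$ norm, and its mass
outside a ball of radius $c\lambda^{-\rho}$ is $O(\lambda^{-\infty})$. We use this
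without further comment.

\begin{prop}\label{prop:window}
Assume that $\rho<1/\tau(\sigma)$, or that $\sigma\in T_p^*M$ is not
characteristic. Then there are a number $\mu$, a neighborhood $U$ of $p$, an open
cone $\Gamma\ni\sigma$ and a function $\tilde\psi\in\cinfty_c(\R^N)$ such that
\begin{equation}\label{eq:window}
 |\psi_\eta u(q)|\le C\lambda^\mu\sup_{B(q,\lambda^{-\rho})}|\tilde\psi_\eta Du|
 +O(\lambda^{-\infty})\sup|u| .
\end{equation}
This holds uniformly for $q\in U$, large $\eta\in\Gamma$, Schwartz functions $u$,
and $\psi$ in a bounded subset of $\cinfty_c(B(0,1))$.
\end{prop}

\begin{proof}
Let $\ell_j(y,\eta)=\eta''_j+a_j(y)\cdot\eta'$. We conjugate by $e^{i\eta\cdot y}$
and rescale by $y=q+\lambda^{-\rho}\tilde y$. Then $\psi_\eta$ becomes the
semiclassical operator with symbol $\psi(\tilde\eta)$ and small parameter
$\hbar=\lambda^{2\rho-1}$. The operator $(iW)^{-1}D_j$ becomes a semiclassical
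differential operator with scalar principal symbol $c_j+e_j$, where
\[
 c_j=\frac{\ell_j(q,\eta)}W,\qquad
 e_j=\frac{\ell_j(y,\eta)-\ell_j(q,\eta)}W+\ell_j(y,\tilde\eta).
\]
For $|\tilde y|\le2$ the $e_j$ are uniformly bounded symbols of order one, and
$e_j=\tilde\eta''_j+O(1+|\tilde\eta'|)$.

We use the semiclassical elliptic parametrix \cite[Appendix E]{DZ} in the
following form. Let $B$ be a semiclassical operator of order zero. Assume that its
wave front set lies in a fixed compact subset of $\{|\tilde y|<1\}$, near which
$\tilde\psi=1$ and on which $|c+e|\ge c_0(1+|c|)$ with $c_0>0$. Then
$B=\sum_jQ_j\tilde\psi_\eta W^{-1}D_j+O(\hbar^\infty)$, where the $Q_j$ have
uniformly bounded symbols and are microlocalized in the same compact set. Such
operators are uniformly bounded on $L^\infty$. Hence
\begin{equation}\label{eq:elliptic}
 \sup|Bu|\le C\mathcal R,\qquad\text{where}\quad
 \mathcal R=\sup_{B(q,\lambda^{-\rho})}|\tilde\psi_\eta Du|
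 +O(\lambda^{-\infty})\sup|u| .
\end{equation}

There is a constant $C_1$ such that, if $|c|\ge C_1$, the ellipticity condition
holds on all of $\{|\tilde y|\le1,\ |\tilde\eta|\le1\}$. In this case
\eqref{eq:window} follows from \eqref{eq:elliptic}. If $\sigma$ is not
characteristic and $U$, $\Gamma$ are small, this is the only case which occurs.

Assume now that $|c|\le C_1$. There is a constant $C_2\ge1$ such that $|c+e|\ge1$
whenever $|\tilde y|\le1$, $|\tilde\eta'|\le5$ and $|\tilde\eta''|\ge C_2$. We
choose three smooth cutoffs:
\begin{itemize}
\item $b\in\cinfty_c(\R^N)$, equal to $1$ on
$\{|\tilde\eta'|\le5,\ |\tilde\eta''|\le C_2+1\}$;
\item $\beta=\beta(\tilde\eta')$, equal to $1$ for $|\tilde\eta'|\le3$ and
supported in $\{|\tilde\eta'|\le4\}$;
\item $\tilde\psi\in\cinfty_c(\R^N)$, equal to $1$ near $\supp b$.
\end{itemize}
Let $v=b_\eta u$. Then
\[
 \beta_\eta D_jv=\beta_\eta b_\eta\tilde\psi_\eta D_ju+\beta_\eta[D_j,b_\eta]u .
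\]
Over $|\tilde y|<1$, the last operator is microlocalized in
$\supp\beta\cap\supp db$, where the system is elliptic. So
\eqref{eq:elliptic} gives
\begin{equation}\label{eq:Dv}
 |\beta_\eta D_jv|\le C\lambda\mathcal R\quad\text{on }B(q,\lambda^{-\rho}/2).
\end{equation}

Choose $\rho<\rho_1<1/\tau(\sigma)$, so that $W=\lambda^{\rho_1-\rho}\Lambda$. We
use the transform $G$ with base point $q_1\in B(q,\lambda^{-\rho}/4)$ and with
$|\zeta-\eta'|\le2W$. If $U$ and $\Gamma$ are small, Proposition~\ref{prop:core}
applies; call its exponent $\mu_1$. By Lemma~\ref{lem:G}(c), the function
$(1-\beta_\eta)D_jv$ contributes only $O(\lambda^{-\infty})\sup|u|$ to
$\wn{GD_jv}$. By Lemma~\ref{lem:G}(a) and \eqref{eq:Dv} we conclude that
$\wn{GD_jv}\le C\lambda\mathcal R$. Proposition~\ref{prop:core} and
Lemma~\ref{lem:G}(d) now yield
\[
 |\Op(g_\zeta)v|\le C\lambda^{\mu_1+1}\mathcal R
 \quad\text{on }B(q,\lambda^{-\rho}/4).
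\]
Finally, $\int g_\zeta\,d\zeta=(4\pi\Lambda^2)^{m/2}$. For $|\xi-\eta|\le W$, the
part of this integral over $|\zeta-\eta'|>2W$ is $O(\lambda^{-\infty})$ together
with all its derivatives. Therefore
\[
 \psi_\eta u=\psi_\eta v=(4\pi\Lambda^2)^{-m/2}\int_{|\zeta-\eta'|\le2W}
 \psi_\eta\Op(g_\zeta)v\,d\zeta+O(\lambda^{-\infty})\sup|u| ,
\]
and \eqref{eq:window} follows with $\mu=\mu_1+m+1$.
\end{proof}

\begin{cor}\label{cor:repr}
In the situation of Proposition~\ref{prop:window}, there are matrix-valued
measures $\mathfrak m_j$ and matrix-valued functions $R$, depending on $q$, $\eta$
and $\psi$, such that
\begin{equation}\label{eq:repr}
 \psi_\eta u(q)=\sum_j\langle\mathfrak m_j,\tilde\psi_\eta D_ju\rangle
 +\langle R,u\rangle\qquad\text{for all }u\in\bigcup_sH^s(\R^N).
\end{equation}
The $\mathfrak m_j$ are supported in the closed ball $\bar B(q,\lambda^{-\rho})$
and have mass $O(\lambda^\mu)$, and $\|R\|_{H^K}=O(\lambda^{-\infty})$ for every
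$K$.
\end{cor}

\begin{proof}
By \eqref{eq:window} and the Hahn--Banach theorem, \eqref{eq:repr} holds for
Schwartz functions, with a linear remainder of size $O(\lambda^{-\infty})\sup|u|$.
Apply this identity to $b'_\eta u$, where $b'\in\cinfty_c$ equals $1$ near
$\supp\tilde\psi$. As operators from $H^{-K}$ to $L^\infty$, the multiplier
$b'_\eta$ has norm $O(\lambda^{K+N})$ and $\tilde\psi_\eta D_j(1-b'_\eta)$ has norm
$O(\lambda^{-\infty})$. So the remainder is $O(\lambda^{-\infty})\|u\|_{H^{-K}}$
for every $K$, and the identity extends by density.
\end{proof}

\section{Approximate solutions attached to a trap}\label{sec:quasimodes}

Assume that there is a $k$-trap at $\sigma$, with $k>1$. We use the notation
\eqref{eq:g} and put
\[
 A=(\log r)^2,\qquad\lambda=A/\eps,\qquad s=r/A=\lambda^{-1/k+o(1)} .
\]
Let $H=H(t_q;\cdot)$, and let $e$ be a constant unit vector in the fiber of $E$.
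Fix a smooth function $\chi_1$ on $\R$ with $\chi_1=1$ on $(-\infty,1/3]$ and
$\chi_1=0$ on $[2/3,\infty)$. Note that $e^{-A/3}$ is negligible.

\begin{lem}\label{lem:quasimode}
There are points $\tilde q\to p$ and sections $u\in\cinfty_c(B(\tilde q,2s))$ such
that:
\begin{enumerate}
\item[(a)] $\sup|u|\le C$, and every derivative of $u$ is moderate;
\item[(b)] $Du$ and each of its derivatives are negligible on $B(\tilde q,s)$;
\item[(c)] $u(\tilde q+y/\lambda)\to e^{i\sigma\cdot y}e$ in
$\mathcal C^1_{\mathrm{loc}}(\R^N)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde q$ be a minimum point of $g$ on $\bar S$. Since $g(\tilde q)\le0$, we
have $\tilde q\in S$, $\imag h(\tilde q)\le0$ and $|\tilde q-q|<r/\sqrt2$. On
$S\cap B(\tilde q,2s)$, the inequality $g\ge g(\tilde q)$ gives
$\lambda(\imag h-\imag h(\tilde q))\ge-8$. Choose $\chi_2\in\cinfty_c(B(0,2))$
equal to $1$ on $B(0,1)$. Put
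\[
 u=\chi_1\Bigl(\frac{\imag h}\eps\Bigr)\,\chi_2\Bigl(\frac{y-\tilde q}s\Bigr)\,
 e^{i\lambda(h-h(\tilde q))}He\quad\text{on }S,
\]
and $u=0$ elsewhere. This is smooth, because $\imag h=\eps$ on
$\partial S\cap B(q,r)$, and (a) holds. Where the derivative of the first cutoff is
nonzero, the exponential has modulus at most $e^{-A/3}$. Since $L_jh$ and $D_jH$
are negligible with all their derivatives, (b) follows. Finally, $dh\to\sigma$
uniformly on $S$, and $1/\lambda=o(\eps)$, $1/\lambda=o(s)$. So for fixed $R$ the
ball $B(\tilde q,R/\lambda)$ eventually lies in $S$, and both cutoffs equal $1$ on
it. This gives (c).
\end{proof}

\begin{prop}\label{prop:subelliptic}
Let $a$ be as in Definition~\ref{def:parametrix} and let $\gamma>0$. If
\[
 \|\Op(a)u\|_{H^\gamma}\le C\bigl(\|Du\|_{L^2}+\|u\|_{L^2}\bigr)
\]
for all smooth $u$ supported near $p$, then $\tau(\sigma)\le1/\gamma$.
\end{prop}

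\begin{proof}
Given a $k$-trap with $k>1$, let $u=\chi_1(g)e^{i\lambda\real h-Ag}He$. It has
compact support in $S$. All norms without index are $L^2$ norms. Since $g(q)=0$ and
$dg$ is moderate, $\|u\|$ has a moderate inverse. The exponent equals
$i\lambda h-2A|y-q|^2/r^2$, and the terms containing $\chi_1'$ are negligible. Hence
\[
 \|Du\|\le\frac{CA}r\|u\|,\qquad
 \|(\partial_y-i\lambda\sigma)u\|=o(\lambda)\|u\| .
\]
By the second relation, $\hat u$ concentrates in $|\eta-\lambda\sigma|=o(\lambda)$.
As the support of $u$ shrinks to $p$, we get
$\|\Op(a)u\|_{H^\gamma}\ge c\lambda^\gamma\|u\|$. So
$\lambda^\gamma\le CA/r=\lambda^{1/k+o(1)}$, and $k\le1/\gamma$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

The metric $|d\eta|/|\eta|^{1-\rho}$ is slowly varying for $|\eta|\ge1$. By
\cite[Theorem 1.4.10]{Hor}, there are points $\eta_\nu$ and a partition of unity
for large frequencies, subordinate to the balls $B(\eta_\nu,W_\nu)$, where
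$\lambda_\nu=|\eta_\nu|$ and $W_\nu=\lambda_\nu^{1-\rho}$. Any fixed dilates of
these balls have bounded overlap, and $O(2^{lN})$ of the $\eta_\nu$ satisfy
$\lambda_\nu\le2^l$. If $a_0(\eta)\in S^0_{1,0}$ is supported where $|\eta|$ is
large, this gives a decomposition
\begin{equation}\label{eq:partition}
 \Op(a_0)=\sum_\nu\psi^\nu_{\eta_\nu},\qquad
 (\psi^\nu)\text{ bounded in }\cinfty_c(B(0,1)).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
Fix $0<\rho<1/\tau(\sigma)$. We may assume that $u$ has compact support. Write
$Du=f_1+f_2$, where $f_1\in H^s$, both terms have compact support, and
$\sigma\notin\WF(f_2)$. For $q$ in a neighborhood $U'\subset U$ of $p$ and $\eta$
in a conic neighborhood $\Gamma'\subset\Gamma$ of $\sigma$, we then have
$|\tilde\psi_\eta Du|\le C\lambda^{N/2-s}$ on $\bar B(q,\lambda^{-\rho})$. By
\eqref{eq:repr},
\[
 |\psi_\eta u|\le C\lambda^{\mu+N/2-s}\quad\text{on }U'.
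\]
Let $a_0$ be supported in a smaller cone and equal to $1$ for large $\eta$ near the
ray through $\sigma$. Let $s'=s-\mu-2N$. Summing over \eqref{eq:partition} shows
that $\Op(|\eta|^{s'}a_0)u$ is bounded on $U'$. Hence $u\in H^{s'}$ at $\sigma$,
which is the assertion with loss $\mu+2N$. If $\sigma\notin\WF(Du)$, we can take
$f_1=0$. Then $U'$ and $a_0$ do not depend on $s$, and so $\sigma\notin\WF(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(i)}]
Let $a_0$ be supported in a closed subcone of $\Gamma$ and equal to $1$ for large
$\eta$ near the ray through $\sigma$. Let $\chi_0\in\cinfty_c(U)$ equal $1$ near
$p$. Choose a Schwartz function $\vartheta$ whose Fourier transform equals $1$ on
$B(0,1)$ and is supported in $B(0,2)$. By the sampling formula,
\[
 \psi^\nu_{\eta_\nu}u(y)=\sum_{q\in W_\nu^{-1}\mathbb Z^N}
 \vartheta(W_\nu(y-q))\,e^{i\eta_\nu\cdot(y-q)}\,\psi^\nu_{\eta_\nu}u(q).
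\]
We multiply by $\chi_0(y)$, sum over $\nu$, and insert \eqref{eq:repr} for $q\in U$.
The terms with $q\notin U$ add up to an operator with smooth kernel, because
$\vartheta$ decreases rapidly. The same is true of the terms containing $R$. What
is left is $\sum_j\Op(p_j)D_ju$, where
\[
 p_j(y,\eta)=\chi_0(y)\sum_\nu\tilde\psi\Bigl(\frac{\eta-\eta_\nu}{W_\nu}\Bigr)
 \sum_q\vartheta(W_\nu(y-q))\,e^{i(\eta_\nu-\eta)\cdot(y-q)}
 \int e^{i\eta\cdot(y'-q)}\,d\mathfrak m_j^{\nu,q}(y')
\]
and $q$ runs through the lattice points in $U$. For each $\eta$ only boundedly many
$\nu$ contribute, and for these $\lambda_\nu$ is comparable to $|\eta|$. The
measures have mass $O(\lambda_\nu^\mu)$, and $|y'-q|\le\lambda_\nu^{-\rho}$ on their
supports. So each $\eta$-derivative produces a factor
$O(W_\nu^{-1}+\lambda_\nu^{-\rho})=O(\lambda_\nu^{-\rho})$, and each $y$-derivative
a factor $O(W_\nu)$. Thus $p_j\in S^\mu_{\rho,1-\rho}$, and we have a parametrix
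with $a=\chi_0a_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(ii)}]
Suppose that $\rho>1/\tau(\sigma)$. Then there are a $k$-trap with $k>1$ and a
number $\gamma>0$ such that $\rho(1-\gamma)>1/k$. Let $u$, $\tilde q$, $s$ and
$\lambda$ be as in Lemma~\ref{lem:quasimode}. Let $\chi_0$ and $\psi$ be cutoffs to
small neighborhoods of $p$ and of $\sigma$, equal to $1$ near these points, and put
\[
 \mathcal Tv=\Op\bigl(\psi(\cdot/\lambda)\bigr)(\chi_0v)(\tilde q).
\]
We apply $\mathcal T$ to the identity $\sum\Op(p_j)D_ju=\Op(a)u+Ru$, in which $R$
has a smooth kernel. By (a) and (c) of the lemma, $\mathcal T\Op(a)u=\mathcal Tu+o(1)$
tends to $e$. Since $\|u\|_{L^1}\to0$, also $\mathcal TRu\to0$. It therefore
suffices to show that $\mathcal T\Op(p_j)f\to0$, where $f=D_ju$.

Write $p_j=p'+p''$ with $p'=p_j\,\chi_2(\eta/\lambda^{1-\gamma})$, where $\chi_2$ is
as in the proof of the lemma. Since $\delta\le1$,
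\[
 |\partial^\alpha\Op(p')f|\le C_\alpha\lambda^{C+(1-\gamma)|\alpha|}
\]
with $C$ independent of $\alpha$. As $\psi$ vanishes near the origin,
$\mathcal T\Op(p')f$ is negligible.

For large $K$, the kernel of $\Op(p'')$ is bounded off the diagonal by
\[
 C_K|y-y'|^{-K}\lambda^{(1-\gamma)(\mu+N-\rho K)} .
\]
Since $s=\lambda^{-1/k+o(1)}$, the kernel is negligible for $|y-y'|\ge s/4$. Split
$f$ with the cutoff $\chi_2(2(y-\tilde q)/s)$. One part is negligible with all its
derivatives. The other is moderate and vanishes on $B(\tilde q,s/2)$. Hence
$\Op(p'')f$ is negligible on $B(\tilde q,s/4)$, and it is moderate everywhere.
Since $\lambda s=\lambda^{1-1/k+o(1)}$, it follows that $\mathcal T\Op(p'')f$ is
negligible. We have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cauchy}]
Let $k>\tau(p)$, and choose $\rho$ and $k'$ with $\tau(p)<1/\rho<k'<k$. By
compactness of the unit sphere, \eqref{eq:window} holds for all large $\eta$, with
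a single choice of $\mu$ and $U$; the function $\tilde\psi$ in its proof does not
depend on $\sigma$. Let $v=\chi u$, where $\chi$ is a standard cutoff at scale $r$,
supported in $B(q,r)$ and equal to $1$ on $B(q,r/2)$.

The frequencies $|\eta|\le2r^{-k'}$ contribute at most $Cr^{-k'}\sup|u|$ to
$dv(q)$. We decompose the remaining part by \eqref{eq:partition}. In each window,
$r\ge c\lambda^{-1/k'}$ exceeds $\lambda^{-\rho}$ by a power of $\lambda$. So on
$B(q,\lambda^{-\rho})$ we have
$\tilde\psi_\eta((L_j\chi)u)=O(\lambda^{-\infty})\sup|u|$, while
\[
 |\tilde\psi_\eta(\chi Du)|\le C_K(\lambda r)^{-K}\|Du\|_{\mathcal C^K(B(q,r))}
 \le C_K'\lambda^{-K/2}\|Du\|_{\mathcal C^K(B(q,r))} .
\]
We apply \eqref{eq:window}, with an extra factor $\lambda$ for the derivative, and
sum over the windows. For $K>2(\mu+N+2)$ and small $r$ this gives
\eqref{eq:cauchy}.

If $k<\tau(p)$, there is a $k_1$-trap at some $\sigma$ with $k_1>\max(k,1)$. Apply
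\eqref{eq:cauchy} on $B(\tilde q,s)$ to the sections of Lemma~\ref{lem:quasimode}.
The left side is comparable to $\lambda=s^{-k_1+o(1)}$ and the right side is
$O(s^{-k}+1)$, whatever the value of $K$. So \eqref{eq:cauchy} fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:autos}]
We recall the definitions from \cite{LB}. The Lie derivative $\mathcal L_L$ makes
$\mathrm T'$, and hence $(\mathrm T')^*$, a $\crb$-bundle. A real vector field $X$
is an infinitesimal automorphism if $DX^\sharp=0$, that is, if
\begin{equation}\label{eq:auto}
 L(\omega(X))=(\mathcal L_L\omega)(X)
\end{equation}
for all sections $L$ of $\crb$ and $\omega$ of $\mathrm T'$. The structure is
nondegenerate at $p$ if the smooth real sections $\theta$ of $\mathrm T'$, together
with their iterated Lie derivatives along $\crb$, span $\mathrm T'_p$.

By ellipticity, $\WF(X^\sharp)\subset\mathrm T^0$. So (i) follows from
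Theorem~\ref{thm:regularity}. In case (ii), the same theorem shows that
$\WF(X^\sharp)$ contains no pair $\pm\sigma$ over $p$. The distribution $\theta(X)$
is real, so its wave front set is symmetric, and it is contained in
$\WF(X^\sharp)$. Hence $\theta(X)$ is smooth near $p$. By \eqref{eq:auto}, so is
$\omega(X)$ for every iterated Lie derivative $\omega$ of $\theta$. Finitely many of
these forms span $\mathrm T'$ near $p$, and therefore $X^\sharp$ is smooth there.
\end{proof}

\end{document}
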